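\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}

\title{Sobolev embeddings and universality of the $\Phi^4$ field\\ on Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that the Euclidean $\Phi^4$ field is a continuous function of the underlying Dirichlet form throughout the subcritical range. The only hypothesis on the geometry is an embedding of the Dirichlet space into $L^{2p}(E;\mu)$ for some $p>2$, where $\mu$ is a probability measure.

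To every finite network with such an embedding we attach a mass counterterm. For all couplings and masses, we prove that two networks whose resolvents are close in operator norm have $\phi^4$ fields which are close in total variation, once an arbitrarily small white noise is added. Hence convergence of the resolvents implies convergence of the fields along the whole sequence. The limit does not depend on the approximating networks and is not Gaussian. For $p>5/2$ the counterterm is explicit and the dependence is H\"older continuous. As applications, we treat general Dirichlet spaces and random conductance models.
\end{abstract}

\section{Introduction}

In this paper, we study what the Sobolev embedding of a Dirichlet space implies for the interacting field built on that space.

On $\mathbb{R}^d$, each of the following holds exactly when $d<4$:
\begin{align}
&\text{$H^1(\mathbb{R}^d)$ is continuously embedded into $L^{2p}(\mathbb{R}^d)$ for some $p>2$,}\label{i1}\\
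&\text{the resolvent kernel satisfies $\textstyle\sup_x\int r_1(x,y)^2dy<\infty$,}\label{i2}\\
&\text{two independent Brownian paths intersect.}\label{i3}
\end{align}
For the last statement see \cite{DEK}. Mori \cite{Mori} proved that \eqref{i1} implies \eqref{i2} for general Dirichlet forms, and applied the resulting $L^p$-Kato classes to intersection measures. Much of the interest in such measures goes back to Symanzik \cite{Sym}, who represented the $\Phi^4$ field as a gas of paths interacting at their intersections. His picture suggests that \eqref{i1} alone should produce a $\Phi^4$ field, determined by the Dirichlet form and insensitive to the way the form is approximated.

Our purpose is to prove this. Let $\E$ be the Dirichlet form of a finite network, regarded as a form on step functions over a probability space $(E,\mu)$. Let $R_1$ be its $1$-order resolvent, with kernel $r_1$. We assume
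\begin{equation}\label{Sob}
\|u\|_{L^{2p}(E;\mu)}^2\le S\,\E_1(u)\qquad\text{for some }p>2,
\end{equation}
and we consider the random step function $\phi$ whose law is proportional to
\begin{equation}\label{law}
\exp\Bigl\{-\frac12\E(\phi)-\int_E\Bigl(\frac\lambda4\phi^4+\frac{a+b}2\phi^2\Bigr)d\mu\Bigr\}\,d\phi .
\end{equation}
Here $\lambda>0$ and $b\in\mathbb{R}$ are arbitrary, and the function $a$ is a counterterm. We give a rule for choosing $a$ under which the following hold, uniformly over all networks satisfying \eqref{Sob}.
\begin{itemize}
\item The law of $\phi$ plus a small white noise is a uniformly continuous function of $R_1$, from the operator norm to the total variation distance (Theorem \ref{main}).
\item If the resolvents converge, then the fields converge to a non-Gaussian field which depends on the networks only through the limiting resolvent (Theorem \ref{limit}).
\end{itemize}
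When $p>5/2$, a range which contains dimension three, the dependence is H\"older continuous and one can take
\begin{equation}\label{explicit}
a(x)=-3\lambda r_1(x,x)+6\lambda^2\int_E r_1(x,y)^3\mu(dy).
\end{equation}
The last integral is the one that defines the $L^3$-Dynkin class of \cite{Mori}. No metric, volume doubling, off-diagonal estimate or regularity of the heat kernel is assumed.

For $2<p\le5/2$ our counterterm is defined by a fixed point equation, which involves choices depending on $(p,S,\lambda)$, and we obtain no rate. The threshold $p>2$ agrees with the triviality theorem on $\mathbb{Z}^4$ \cite{ADC}, but we do not prove a converse for general networks.

\medskip
The $\Phi^4_3$ measure was constructed in the work initiated by Glimm and Jaffe \cite{GJ}; see \cite{BFS,HM,BG} for other approaches and \cite{BDFT} for compact manifolds. Duch, Gubinelli and Rinaldi \cite{DGR} treated the fractional Laplacian on $\mathbb{R}^3$ in the full subcritical range by a tightness argument. On metric measure spaces with sub-Gaussian heat kernels, Chen and Yang \cite{CY} treated a range in which Wick ordering suffices. Dependence on the operator has been studied in periodic homogenization of singular stochastic PDEs by Chen and Xu \cite{CX} and by Hairer and Singh \cite{HS}. Random coefficients are singled out as a much harder problem in \cite{CFX}.

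Several of our tools are borrowed. We use Polchinski's flow equation \cite{Pol} and its interpretation as Eldan's stochastic localization \cite{Eld,BBD}. Truncated flow equations are used in \cite{DGR,GM}. A priori bounds by correlation inequalities and continuity in a parameter go back to Brydges, Fr\"ohlich and Sokal \cite{BFS}.

The main obstacle is that renormalization usually rests on Taylor expansion, which is not available here. We move the non-local part of the divergent quadratic terms into the Dirichlet form instead. This adds a jump part of indefinite sign, which is of lower order in the sense of forms, and Moser's iteration \cite{Mos} shows that the implication from \eqref{i1} to \eqref{i2} survives it.

\medskip
The paper is arranged as follows. Section \ref{S2} gives the framework and the estimates for signed perturbations. In Section \ref{S3} we construct approximate effective potentials and the counterterm. Section \ref{S4} contains the main results. Section \ref{S5} applies them to Dirichlet spaces and to homogenization.

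\section{Networks and their resolvents}\label{S2}

\subsection{Framework}

Let $(E,\mu)$ be a probability space. Integrals over $E$ are taken with respect to $\mu$. We write $\|\cdot\|_q$ for the norm of $L^q(E;\mu)$ and $\la u,v\ra=\int uv$. For a random variable $X$ we write $\|X\|_{(r)}=\EE[|X|^r]^{1/r}$.

\begin{Def}
A \emph{network} is a finite partition of $E$ into cells of positive measure, together with a form
\[
\E(u)=\frac12\iint J(x,y)|u(x)-u(y)|^2
\]
on the space $\F$ of functions that are constant on the cells. Here $J\ge0$ is symmetric and constant on products of cells. We put $\E_s(u)=\E(u)+s\|u\|_2^2$. The class of networks satisfying \eqref{Sob} is denoted by $\mathfrak{N}(p,S)$.
\end{Def}

Let $L$ be the operator of $\E$ on $\F$. Put $R_s=(L+s)^{-1}$, with kernel $r_s$, and $T_s=sR_s$. The operator $T_s$ is Markovian, and
\begin{equation}\label{Ts}
\frac12\iint T_s(x,y)|u(x)-u(y)|^2\le \E(u)/s .
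\end{equation}
Resolvents are extended by zero on $\F^\perp\subset L^2(E;\mu)$. We use the same letter for an operator and its kernel. Thus $K^2(x,y)$ is the kernel of the operator square, and $I(x,y)$ is the kernel of the identity of $\F$.

The measure \eqref{law} is an even ferromagnetic $\phi^4$ measure, whatever $a$ and $b$ are. By the Griffiths inequalities \cite{Gin}, all its moments are non-negative, and
\begin{equation}\label{Gr}
\EE[\la\phi,f\ra^3\la\phi,g\ra]\ge\EE[\la\phi,f\ra^2]\,\EE[\la\phi,f\ra\la\phi,g\ra]\qquad(f,g\ge0).
\end{equation}
Newman's inequality \cite{New,SG} says that $\EE[\la\phi,g\ra^{2n}]\le(2n-1)!!\,\EE[\la\phi,g\ra^2]^n$ for $g\ge0$. Hence, for complex $f$ and $r<\infty$,
\begin{equation}\label{Ne}
\|\la\phi,f\ra\|_{(r)}\le c_r\|\la\phi,g\ra\|_{(2)}\qquad\text{whenever }|f|\le g .
\end{equation}

From now on we fix $p>2$, $S$ and $\lambda>0$, and all networks belong to $\mathfrak{N}(p,S)$. We also fix an irrational $\kappa$ with $1/(p-1)<\kappa<1$. If $p>5/2$ we require in addition that $1/2<\kappa<2/3$. Put
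\[
\delta=1-\kappa,\qquad\gamma=\delta/4,\qquad\eps=\delta/8 .
\]
The positive constants $c,A,\theta$ may change from line to line. They never depend on the network.

For a kernel $F(x_1,\dots,x_n)$ we set
\[
\|F\|=\max_i\sup_{x_i}\int|F|\prod_{l\ne i}\mu(dx_l),\qquad
[F]=\max_{i,l}\sup_{\E_1(u)\le1}\int_{E^n}|F|\,|u(x_i)-u(x_l)|^2,
\]
where $u\in\F$ is real, and $|F|_1=\int_{E^n}|F|$. For $n=2$, the norm $\|F\|$ bounds the operator norm on every $L^q$. The seminorm $[F]$ measures how far $F$ is from being local.

\subsection{Perturbation by signed jump kernels}

Let $\mathbb{B}$ be the Banach space of measurable families $\pi=(\pi_s)_{s\ge1}$ of complex symmetric kernels on the network, with norm
\[
\|\pi\|_{\mathbb{B}}=\sup_{s\ge1}\bigl(s^{2\gamma}\|\pi_s\|+s^{1+2\gamma}[\pi_s]\bigr).
\]
For $x,y$ in different cells let $\Pi(x,y)=\int_1^\infty|\pi_s(x,y)|ds$, and let $\Pi=0$ otherwise. Define
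\[
P_\pi u(x)=\int_1^\infty\!\!\int\pi_s(x,y)(u(x)-u(y))\mu(dy)\,ds,\qquad
\Pc(u)=\frac12\iint\Pi(x,y)|u(x)-u(y)|^2 .
\]
We use the bound on $\|\pi_\sigma\|$ for $\sigma\le s$ and the bound on $[\pi_\sigma]$ for $\sigma>s$. This gives
\begin{equation}\label{form}
\Pc(u)\le c\|\pi\|_{\mathbb{B}}\,s^{-2\gamma}\E_s(u)\qquad(s\ge1).
\end{equation}

The second estimate in (i) below is the analogue, for the non-Markovian operator $L+zP_\pi$, of the $L^2$-Kato estimate in \cite[Section 4.2]{Mori}.

\begin{Prop}\label{res}
For every $M$ there is $m_1$ with the following property. If $\|\pi\|_{\mathbb{B}}\le M$, $s\ge m_1$ and $z\in\mathbb{C}$ satisfies $|z|\le s^\gamma$, then $C^z_s=(L+zP_\pi+s)^{-1}$ exists, and the following hold.
\begin{itemize}
\item[(i)] $\|C_s^z\|\le s^{-1+\eps}$ and $\sup_x\|C_s^z(x,\cdot)\|_2^2\le s^{\kappa-1}$.
\item[(ii)] For each $x$ there is a real $v\in\F$ with $|(C_s^z)^2(x,\cdot)|\le s^{-2}+v^2$ and $\E_s(v)\le s^{-1+\eps}$.
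\item[(iii)] The operator $C_s=C_s^1$ satisfies $[C_s]\le s^{-2+\eps}$ and $\|C_s-R_s\|\le2s^{-1-\eps}$.
\end{itemize}
In particular,
\begin{equation}\label{Cs}
\|C_s\|\le3s^{-1},\qquad\sup|C_s^2|\le s^{\kappa-1},\qquad[C_s^2]\le12s^{-3+\eps}.
\end{equation}
If $\pi$ is real, then also $L+P_\pi+s\ge\frac12(L+s)$.
\end{Prop}

\begin{proof}
The last claim follows from \eqref{form}. For the others we first derive an energy inequality.

For $t\in\mathbb{C}$ put $t^{\la r\ra}=|t|^{r-1}t$. Let $q>1$ and $H=|t|\vee|t'|$. The number $X=(t-t')\overline{(t^{\la q-1\ra}-t'^{\la q-1\ra})}$ satisfies the elementary comparisons
\begin{equation}\label{elem}
\operatorname{Re}X\asymp|X|\asymp|t^{\la q/2\ra}-t'^{\la q/2\ra}|^2\asymp H^{q-2}|t-t'|^2 .
\end{equation}
The constants depend only on $q$, and are at most $cq^2$ when $q\ge2$.

Let $g,g'$ be real with $|g|\ge|g'|$. Put $Y=|g|H^{q/2-1}|t-t'|$ and $Y'=H^{q/2}|g-g'|$. Then
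\[
(t-t')\overline{(g^2t^{\la q-1\ra}-g'^2t'^{\la q-1\ra})}
\]
differs from $g^2X$ by at most $2YY'$. Also $gt^{\la q/2\ra}-g't'^{\la q/2\ra}$ differs from $g(t^{\la q/2\ra}-t'^{\la q/2\ra})$ by at most $Y'$.

Now let $f=(L+zP_\pi+s)u$, let $g\in\F$ be real, and put $v=gu^{\la q/2\ra}$. We multiply the equation by $g^2\bar u^{\la q-1\ra}$, integrate, and take real parts. The remarks above give
\begin{equation}\label{energy}
\E_s(v)\le c_q\int|f|g^2|u|^{q-1}+c_q\iint(J+|z|\Pi)(x,x')|u(x)|^q|g(x)-g(x')|^2,
\end{equation}
at first with an additional term $c_q|z|\Pc(v)$ on the right. By \eqref{form} this term can be absorbed once $s$ exceeds a threshold depending on $q$. We shall use \eqref{energy} for finitely many $q$ only. With $g=1$ it shows that $C^z_s$ exists and that $\|u\|_q\le c_q\|f\|_q/s$.

We prove (i). Interpolation in \eqref{Sob} gives $\|v\|_4^2\le cs^{(\kappa_0-1)/2}\E_s(v)$, where $\kappa_0=1/(p-1)<\kappa$. So \eqref{energy} with $g=1$ and $q\ge2$ yields
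\[
\|u\|_{2q}\le c_qs^{(\kappa_0-1)/2}\|f\|_2 .
\]
To reach $L^\infty$ we need all $q\ge2$ at a fixed $s$. We absorb $|z|\Pc(v)$ by using \eqref{form} with $s(cq)^{4/\gamma}$ in place of $s$. In view of the constants in \eqref{elem}, this gives
\[
\|u\|_{pq}^q\le S\E_1(u^{\la q/2\ra})\le(csq)^Ay_q^q,\qquad y_q:=\|u\|_{2q}\vee s^{-1}\|f\|_2 ,
\]
with $c$ and $A$ independent of $q$. Thus $y_{pq/2}\le(csq)^{A/q}y_q$. Since $p/2>1$, iteration gives $\|u\|_\infty\le cs^{A/q}y_q$, with a new $A$ independent of $q$.

Let $\eta>0$, and fix $q$ with $A/q\le\eta$. The two bounds on $\|u\|_{2q}$ show that
\[
\|u\|_\infty\le cs^{-1+\eta}\|f\|_\infty,\qquad\|u\|_\infty\le cs^{(\kappa_0-1)/2+\eta}\|f\|_2 .
\]
The kernel is symmetric, so (i) follows for small $\eta$ and large $s$.

For the remaining claims take $q=1+\eta$, and note that
\begin{equation}\label{trunc}
|t|\le s^{-2}+s^{2\eta}|t|^q .
\end{equation}
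Apply \eqref{energy} with $g=1$, $u=(C_s^z)^2(x,\cdot)$ and $f=C_s^z(x,\cdot)$. Since $|u|\le1$ by (i), we get $\E_s(|u|^{q/2})\le c\|f\|_1\le cs^{-1+\eta}$. So (ii) holds with $v=s^\eta|u|^{q/2}$.

Next let $z=1$, and let $w$ be real with $\E_1(w)\le1$. Apply \eqref{energy} with $u=C_s(\cdot,y)$ and $g=w-w(y)$. Then $fg^2=0$. By H\"older's inequality $\sup_x\int|C_s(x,y)|^q\mu(dy)\le cs^{-1+2\eta}$. Integrating in $y$, we obtain
\[
s\iint|C_s(x,y)|^q|w(x)-w(y)|^2\le cs^{-1+2\eta}(\E(w)+\Pc(w))\le cs^{-1+2\eta}.
\]
Together with \eqref{trunc}, this gives $[C_s]\le cs^{-2+4\eta}$.

Finally, $z\mapsto C_s^z-R_s$ is holomorphic, vanishes at $0$, and has norm at most $2s^{-1+\eps}$ for $|z|\le s^{2\eps}$. The Schwarz lemma completes the proof of (iii). For \eqref{Cs} use $\|R_s\|=1/s$ and $[C_s^2]\le4\|C_s\|[C_s]$.
\end{proof}

\section{Effective potentials and counterterms}\label{S3}

In this section, we solve the flow equation up to a large finite order. The arguments are deterministic. The goals are Propositions \ref{fixed}, \ref{expl} and \ref{dep}.

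\subsection{The truncated flow}

Fix an integer $k\ge30/\delta$. Let $\pi$ and $C_s$ be as in Proposition \ref{res}, and let $m_*\ge m_1$. For $1\le j\le k$ and $s\ge m_*$ we look for polynomials
\[
U^j_s(\varphi)=\sum_{n=2,4,\dots,2j+2}\frac1{n!}\int_{E^n}F_s^{j,n}(x_1,\dots,x_n)\varphi(x_1)\cdots\varphi(x_n),
\]
with symmetric kernels, such that, up to terms constant in $\varphi$,
\begin{equation}\label{flow}
\partial_sU^j_s=-\frac12\tr(C_s^2\nabla^2U^j_s)+\frac12\sum_{i+i'=j}\la\nabla U^i_s,C_s^2\nabla U^{i'}_s\ra .
\end{equation}
Gradients refer to $\la\cdot,\cdot\ra$. The boundary conditions are:
\begin{itemize}
\item the quartic part of $U^1_s$ is $\frac\lambda4\int\varphi^4$;
\item $F^{j,2}_{m_*}=0$ if $j\delta<1$;
\item every other kernel tends to $0$ as $s\to\infty$.
\end{itemize}
We put $U_s=\sum_{j\le k}U_s^j$. A dot denotes $\partial_s$.

\begin{Lem}\label{kern}
This problem has a unique solution. With $c$ independent of $m_*$,
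\begin{align}
\|F_s^{j,n}\|+s\|\dot F_s^{j,n}\|&\le cs^{e(j,n)},\qquad e(j,n):=1-j\delta-\kappa(n-2)/2,\label{k1}\\
[\dot F_s^{j,n}]&\le cs^{-1-\delta-\kappa(n-2)/2}.\label{k2}
\end{align}
\end{Lem}

\begin{proof}
We use induction on increasing $j$ and, for fixed $j$, on decreasing $n$. The kernel $F^{1,4}$ is constant and local, and $e(1,4)=0$. Otherwise $\dot F^{j,n}$ is a linear combination of symmetrized kernels of two types:
\begin{itemize}
\item a \emph{loop}, in which two arguments of $F^{j,n+2}$ are integrated against $C_s^2$;
\item a \emph{tree}, in which $C_s^2$ joins one argument of $F=F^{i,n_1}$ to one argument of $F'=F^{i',n_2}$, where $i+i'=j$ and $n_1+n_2=n+2$.
\end{itemize}
Forming a loop multiplies $\|\cdot\|$ and $[\,\cdot\,]$ by at most $\sup|C_s^2|$. A tree has norm at most $\|F\|\|C_s^2\|\|F'\|$, and seminorm at most
\[
3\bigl([F]\,\|C_s^2\|\,\|F'\|+\|F\|\,[C_s^2]\,\|F'\|+\|F\|\,\|C_s^2\|\,[F']\bigr).
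\]
By \eqref{Cs} we get $\|\dot F^{j,n}\|\le cs^{e(j,n)-1}$. The exponent $e(j,n)$ is positive for the kernels prescribed at $m_*$ and negative for those prescribed at $\infty$. Integration gives \eqref{k1}.

Integration of \eqref{k2} for the earlier kernels gives $[F^{i,2}]\le c$, and $[F^{i,n}]\le cs^{-\delta-\kappa(n-2)/2}$ for $n\ge4$. We also have $\|F^{i,n}\|\le cs^{e(1,n)}$ and $\eps\le\delta$. Inserting these bounds proves \eqref{k2}.
\end{proof}

On a fixed network $C_s^2=O(s^{-2})$ in every norm. The same induction then shows that all kernels have limits as $s\to\infty$. We write $U_\infty$ for the limiting polynomial.

\subsection{The counterterm}

We want to choose a real $\pi$ and a function $a$ such that
\begin{equation}\label{match}
\frac12\la\varphi,P_\pi\varphi\ra+U_\infty(\varphi)=\int\Bigl(\frac\lambda4\varphi^4+\frac a2\varphi^2\Bigr).
\end{equation}
Define $\Psi(\pi)_s=\sum_{j\delta<1}\dot F_s^{j,2}$ for $s\ge m_*$, and $\Psi(\pi)_s=0$ for $s<m_*$.

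\begin{Prop}\label{fixed}
If $m_*$ is a sufficiently large constant, then $\Psi$ maps the ball of radius $1/2$ in $\mathbb{B}$ into itself with Lipschitz constant $1/2$. Its fixed point $\pi$ is real, and \eqref{match} holds with $a(x)=\int_1^\infty\!\int\pi_s(x,y)\mu(dy)\,ds$.
\end{Prop}

\begin{proof}
By Lemma \ref{kern}, on the unit ball we have $\|\Psi\|_{\mathbb{B}}\le cm_*^{-\delta/2}\le1/4$. For each $s$, the kernel $\Psi(\pi)_s$ is holomorphic in $\pi$ along complex lines. Cauchy's estimate gives the Lipschitz bound. Since $\Psi$ preserves real families, the fixed point is real.

The quadratic part of $U_\infty$ has kernel $Q=\int_1^\infty\pi_s\,ds$. The operator $P_\pi+Q$ is multiplication by $Q1=a$.
\end{proof}

\begin{Prop}\label{expl}
Suppose $p>5/2$, and let $\pi_s(x,y)=-6\lambda^2\partial_s\bigl(r_s(x,y)^3\bigr)$. Then $\|\pi\|_{\mathbb{B}}\le c$. Take $m_*=m_1$. There is a kernel $Z$ with $\|Z\|\le c$ such that, if the condition $F_{m_*}^{2,2}=0$ is replaced by $F_{m_*}^{2,2}=Z$, then \eqref{k1} remains true and \eqref{match} holds with the counterterm \eqref{explicit}.
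\end{Prop}

\begin{proof}
Here $1/3<\delta<1/2$. Proposition \ref{res} with $\pi=0$ and the resolvent equation give $\sup R_s^2\le cs^{-\delta}$ for all $s\ge1$. By \eqref{Ts}, $[r_s]\le2s^{-2}$. Since
\[
r_s(x,y)^2=2\int_s^\infty r_\sigma(x,y)R_\sigma^2(x,y)\,d\sigma,\qquad\pi_s(x,y)=18\lambda^2r_s(x,y)^2R_s^2(x,y),
\]
we get $\|\pi_s\|\le cs^{-2\delta}$ and $[\pi_s]\le cs^{-1-2\delta}$. Hence $\|\pi\|_{\mathbb{B}}\le c$ and $\Pc(u)\le cs^{-2\delta}\E_s(u)$.

We have $\E_\sigma(R_\sigma^2(x,\cdot))=R_\sigma^3(x,x)\le c\sigma^{-1-\delta}$, and therefore
\[
\Pc(r_s(x,\cdot))^{1/2}\le\int_s^\infty\Pc(R_\sigma^2(x,\cdot))^{1/2}d\sigma\le cs^{(1-3\delta)/2}.
\]
Since $P_\pi\ge0$, the operator inequalities $0\le R_s-C_s\le R_sP_\pi R_s$ hold. A positive semidefinite kernel is bounded by its largest diagonal entry, so
\begin{equation}\label{RC}
\sup|r_s-C_s|\le cs^{1-3\delta}.
\end{equation}
In particular, $D=r_1-C_{m_*}$ is bounded.

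With the original boundary conditions, $F_\infty^{1,2}=-3\lambda C_{m_*}(x,x)I(x,y)$. So $U^1_\infty$ is, up to a constant, the quartic term Wick ordered with respect to $C_{m_*}$. Let $\zeta$ be centered Gaussian with covariance $C_s$. Up to a constant, the solution of \eqref{flow} at second order is
\[
U_s^2(\varphi)=U^2_\infty(\varphi)-\tfrac12\operatorname{Var}U_\infty^1(\varphi+\zeta).
\]
At $s=m_*$ the quadratic part of this variance is $6\lambda^2\iint C_{m_*}(x,y)^3\varphi(x)\varphi(y)$. Hence $F_\infty^{2,2}=6\lambda^2C_{m_*}(x,y)^3$. Put
\begin{equation}\label{Z}
Z(x,y)=-3\lambda D(x,x)I(x,y)+6\lambda^2\bigl(r_1(x,y)^3-C_{m_*}(x,y)^3\bigr).
\end{equation}
Then $\|Z\|\le c$, because $D$ is bounded and the rows of $r_1$ and $C_{m_*}$ are bounded in $L^2$. Since $e(2,2)>0$, the proof of \eqref{k1} is unaffected by the new boundary value. The quadratic kernel of $U_\infty$ becomes $-3\lambda r_1(x,x)I(x,y)+6\lambda^2r_1(x,y)^3$, which gives \eqref{match}.
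\end{proof}

In the rest of the paper, $(\pi,m_*,U,a)$ is given either by Proposition \ref{fixed} (the \emph{general rule}) or, for $p>5/2$, by Proposition \ref{expl} (the \emph{explicit rule}). The same rule and the same $m_*$ are used for all networks. We write $B=L+P_\pi$, so that $C_s=(B+s)^{-1}$ and $B1=0$.

\subsection{Dependence on the resolvent}

Consider two networks, and mark the objects of the second by a prime. Let $\bar\F$ be the space of step functions of the common refinement of the two partitions.

We extend $U_s$ to $\bar\F$ by solving \eqref{flow} there, with $C_s$ extended by zero and with the same boundary conditions. In \eqref{Z}, $I$ is then the identity of $\bar\F$. Since $C_s$ has range in $\F$, this is indeed an extension. The bound \eqref{k1} still holds, because its proof used only $\|C_s^2\|$ and $\sup|C_s^2|$.

\begin{Prop}\label{dep}
Let $\omega=\|R_1-R_1'\|_{\op}$. There is a function $\Omega$, independent of the networks, with $\Omega(\omega)\to0$ as $\omega\to0$, such that for all $s\ge m_*$
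\[
\|C_s-C_s'\|_{\HS}\le\Omega(\omega),\qquad|F_s^{j,n}-F_s'^{j,n}|_1\le s^A\Omega(\omega).
\]
Under the explicit rule one can take $\Omega(\omega)=c\omega^\theta$.
\end{Prop}

\begin{proof}
Put $\omega_1=\omega+\|C_{m_*}-C'_{m_*}\|_{\op}$. We first prove the two bounds with $c\omega_1^\theta$ in place of $\Omega$, together with the same bound for $\dot F-\dot F'$. This step applies to any real $\pi,\pi'$ of bounded norm.

The resolvent equation gives $\|C_s-C_s'\|_{\op}\le\omega_1$. Since $\tr C_s^2\le s^{\kappa-1}$, the operator $B$ has at most $4s^{1+\kappa}$ eigenvalues below $s$. So the $l$-th singular value of $C_s-C'_s$ is at most $\omega_1\wedge cl^{-1/(1+\kappa)}$. As $\kappa<1$, we get $\|C_s-C_s'\|_{\HS}\le c\omega_1^\theta$. Moreover,
\begin{equation}\label{ee}
|C_s^2-C_s'^2|(x,y)\le e_s(x)+e_s(y),\qquad e_s(x):=\|(C_s-C_s')(x,\cdot)\|_2,
\end{equation}
and $\|e_s\|_1\le c\omega_1^\theta$.

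We now follow the induction of Lemma \ref{kern}. In each loop or tree we replace one factor at a time. The difference is estimated by $|\cdot|_1$ or by \eqref{ee}, and the other factors by \eqref{Cs} and \eqref{k1}. The result is
\[
|\dot F_s^{j,n}-\dot F_s'^{j,n}|_1\le c\min\{s^A\omega_1^\theta,\ s^{e(j,n)-1}\}.
\]
Integration from $m_*$ or from $\infty$ continues the induction, with new $A$ and $\theta$.

Under the explicit rule we must also compare the values \eqref{Z}. By \eqref{RC}, for $\ell\ge m_*$,
\[
D=\int_1^\ell R_s^2\,ds-\int_{m_*}^\ell C_s^2\,ds+O(\ell^{1-3\delta})\quad\text{pointwise}.
\]
Take for $\ell$ a small negative power of $\omega_1$, and use \eqref{ee} for both $R_s$ and $C_s$. Then $|D-D'|(x,y)\le e(x)+e(y)$ for a function $e$ with $\|e\|_1\le c\omega_1^\theta$. Factoring $D$ out of the difference of cubes gives $|Z-Z'|_1\le c\omega_1^\theta$.

It remains to bound $\omega_1$ in terms of $\omega$. We claim that
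\begin{equation}\label{claim}
|\pi_s-\pi_s'|_1\le cs^A\omega^\theta\ \text{ for all }s\quad\Longrightarrow\quad\omega_1\le c\omega^{\theta'}\text{ for some }\theta'>0 .
\end{equation}
Here $\pi_s$ and $\pi_s'$ may be replaced by extensions to $\bar\F$ of bounded norm $\|\cdot\|$, that is, by kernels with the same averages over products of the original cells.

Restricting $\pi$ to $s\le\ell$ changes the form of $B$ by at most $c\ell^{-2\gamma}\E_1$. It therefore changes $C_{m_*}$ by at most $c\ell^{-2\gamma}$ in operator norm. Let $C,C'$ be the resolvents at $m_*$ after this restriction, and let $K,K'$ be the corresponding operators $P_\pi+m_*-1$ and $P_{\pi'}+m_*-1$. From $C=(1-CK)R_1$ and $C'=R_1'(1-K'C')$ we get
\[
C-C'=(1-CK)(R_1-R_1')(1-K'C')-C(K-K')C'.
\]
The first term has norm at most $c\ell^2\omega$. Since $C$ and $C'$ are bounded from $L^2$ to $L^\infty$, the second has norm at most $c\int_1^\ell|\pi_s-\pi'_s|_1ds$. Optimizing in $\ell$ proves \eqref{claim}.

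Under the explicit rule, the hypothesis of \eqref{claim} follows from the formula for $\pi_s$ and the first step applied to $R_s$.

Under the general rule, let $\pi^{(i)}=\Psi^i(0)$. Alternating the first step and \eqref{claim}, we see that the resolvents built from $\pi^{(i)}$ and $\pi'^{(i)}$ differ by at most $c_i\omega^{\theta_i}$. Also $\|\pi-\pi^{(i)}\|_{\mathbb{B}}\le2^{-i}$. By \eqref{form},
\[
\omega_1\le\inf_i\,(c2^{-i}+c_i\omega^{\theta_i}),
\]
which tends to $0$ with $\omega$.
\end{proof}

\section{Main results}\label{S4}

In this section, we first show that $U_s$ describes the true field with a very small error, at every coupling. We then compare two networks.

\subsection{Sobolev embedding implies ultraviolet stability}

By \eqref{match}, the law \eqref{law} is proportional to $\exp\{-\frac12\la\phi,(B+b)\phi\ra-U_\infty(\phi)\}\,d\phi$. Let $W$ be an independent standard Brownian motion in $(\F,\la\cdot,\cdot\ra)$, and put
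\[
h_s=(s-b)\phi+W_{s-b},\qquad\varphi_s=C_sh_s .
\]
Fix an even integer $q\ge12(2k+1)/\delta$, and set
\[
\alpha=\frac12-\frac\delta4,\qquad\beta=\frac12-\frac\delta6,\qquad\text{so that}\quad\frac\kappa2<\alpha<\beta<\frac12 .
\]
We consider the condition
\begin{equation}\tag{H$_m$}
m\ge m_*\vee2|b|,\qquad\|T_s\phi(x)\|_{(2)}\le s^\alpha\quad\text{for all }s\ge m,\ x\in E.
\end{equation}
We first draw consequences from it, with constants independent of $b$. Theorem \ref{stab} then shows that it holds.

\begin{Lem}\label{mom}
Assume {\rm(H$_m$)}. For $s\ge m$, $x\in E$ and $r<\infty$,
\[
\|C_s\phi(x)\|_{(r)}\le c_rs^{\alpha-1},\qquad\|(C_s-R_s)\phi(x)\|_{(r)}\le c_rs^{\alpha-1-\eps}.
\]
Moreover, $\PP(\|\varphi_s\|_q\ge s^\beta\text{ for some }s\ge m)\le cm^{-8}$.
\end{Lem}

\begin{proof}
Let $v\in\F$ be real. By \eqref{Ts} and the Cauchy--Schwarz inequality,
\[
\|(1-T_\sigma)v^2\|_1\le c\|v\|_2(\E(v)/\sigma)^{1/2}\le c(s\sigma)^{-1/2}\E_s(v).
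\]
We use the identity $1=T_s+\sum_\sigma T_\sigma(1-T_{2\sigma})$, where $\sigma$ runs over $s,2s,4s,\dots$. Since $\alpha<1/2$, it gives
\begin{equation}\label{v2}
\|\la\phi,v^2\ra\|_{(2)}\le cs^{\alpha-1}\E_s(v).
\end{equation}
Apply this to $v=1$ and to the function in Proposition \ref{res} (ii). By \eqref{Ne},
\[
\|(C_s^z)^2\phi(x)\|_{(r)}\le c_rs^{\alpha-2+\eps}\qquad(|z|\le s^\gamma).
\]
Integration over $[s,\infty)$ gives $\|C_s^z\phi(x)\|_{(r)}\le c_rs^{\alpha-1+\eps}$. The Schwarz lemma in $z$ yields the second estimate. The first follows from the second, (H$_m$) and \eqref{Ne}.

For $\sigma\le s\le2\sigma$ we have $\varphi_s=(1-(s-\sigma)C_s)C_\sigma h_s$, and hence
\[
\|\varphi_s\|_q\le c\sigma\|C_\sigma\phi\|_q+c\|C_\sigma W_{s-b}\|_q .
\]
The variance of $C_\sigma W_{s-b}(x)$ is at most $c\sigma^\kappa$. By Doob's inequality, the supremum of $\|\varphi_s\|_q$ over this interval has $\|\cdot\|_{(r)}$ norm at most $c_r\sigma^\alpha$ for every $r$. Markov's inequality and a sum over dyadic $\sigma$ finish the proof.
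\end{proof}

Write $\tau=m-b$, so that $m/2\le\tau\le3m/2$. Put
\[
\mathcal{B}=\{\varphi\in\F:\|\varphi\|_q\le2m^\beta\},\qquad g(\varphi)=\exp\Bigl\{-\frac1{2\tau}\la\varphi,(B+b)(B+m)\varphi\ra\Bigr\}.
\]
Let $\rho_m$ be the probability measure proportional to $1_{\mathcal{B}}\,g\,e^{-U_m}\,d\varphi$.

\begin{Prop}\label{eff}
Assume {\rm(H$_m$)}, with $m$ larger than a constant. Then
\[
\rho_m\le(1+cm^{-8})\,\mathrm{Law}(\varphi_m).
\]
In particular, the total variation distance between these measures is at most $cm^{-8}$.
\end{Prop}

\begin{proof}
Let $\PP^0_\varphi$ be the law of $\varphi_s=\varphi+\int_m^sC_\sigma\,dW_\sigma$, $m\le s\le\infty$. We claim that the true law of $(\varphi_s)_{s\ge m}$ is proportional to
\begin{equation}\label{path}
g(\varphi)\,d\varphi\;e^{-U_\infty(\varphi_\infty)}\,d\PP^0_\varphi .
\end{equation}
Indeed, completing the square shows that the joint law of $(\varphi_m,\phi)$ is proportional to
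\[
g(\varphi)\,d\varphi\;e^{-U_\infty(\phi)}N(\varphi,C_m)(d\phi).
\]
Under $N(\varphi,C_m)$, the conditional law of $\phi$ given $(h_\sigma)_{m\le\sigma\le s}$ is $N(\varphi_s,C_s)$. So $\varphi_s$ is then a Gaussian martingale with covariance $C_m-C_s=\int_m^sC_\sigma^2d\sigma$ and limit $\phi$. This proves \eqref{path}.

Let $r=q/(2k+1)$, and suppose $\|\varphi\|_q\le4s^\beta$. We have $\beta-\kappa/2=\delta/3$ and $n-2\le2j$, so \eqref{k1} and H\"older's inequality give
\begin{equation}\label{grad}
\|\nabla U_s^j(\varphi)\|_r\le cs^{1-j\delta/3}\|\varphi\|_q .
\end{equation}
By \eqref{Cs}, $C_s^2$ maps $L^r$ to $L^\infty$ with norm at most $cs^{-2+2/r}$, and $2/r\le\delta/6$. Hence
\begin{equation}\label{drift}
\|C_s^2\nabla U_s(\varphi)\|_q\le cs^{-1-\delta/6}\|\varphi\|_q .
\end{equation}
By \eqref{grad} and the choice of $k$, the remainder
\[
H_s=-\frac12\sum_{i+i'>k}\la\nabla U^i_s,C_s^2\nabla U_s^{i'}\ra
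\]
satisfies $|H_s(\varphi)|\le cs^{-9}$ for these $\varphi$.

It\^o's formula and \eqref{flow} give, under $\PP^0_\varphi$,
\begin{equation}\label{ito}
e^{-U_\infty(\varphi_\infty)}=\mathrm{const}\cdot e^{-U_m(\varphi)}\,\mathcal{Z}\,\exp\Bigl\{-\int_m^\infty H_s(\varphi_s)\,ds\Bigr\}.
\end{equation}
Here $\mathcal{Z}$ is the stochastic exponential of $-\int_m^\infty\la C_s\nabla U_s(\varphi_s),dW_s\ra$, and the constant does not depend on $\varphi$. Let $\mathcal{O}=\{\|\varphi_s\|_q<4s^\beta\text{ for all }s\ge m\}$. We show that
\begin{equation}\label{stay}
1-cm^{-8}\le\EE^0_\varphi[\mathcal{Z};\mathcal{O}]\le1\qquad\text{for every }\varphi\in\mathcal{B}.
\end{equation}

Stop the process when $\|\varphi_s\|_q$ reaches $4s^\beta\wedge\ell$. On the given network the kernels are bounded in $s$, so the stopped exponential satisfies Novikov's condition. Under the measure it defines,
\[
d\varphi_s=-C_s^2\nabla U_s(\varphi_s)\,ds+dN_s
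\]
up to the stopping time, where $N$ is a Gaussian martingale with covariance $C_m-C_s$. For large $m$, \eqref{drift} and Gronwall's lemma give
\[
\|\varphi_s\|_q\le\tfrac54\Bigl(2m^\beta+\sup_{\sigma\le s}\|N_\sigma\|_q\Bigr).
\]
The variance of $N_s(x)$ is at most $cs^\kappa$. As in Lemma \ref{mom}, with probability at least $1-cm^{-8}$ the supremum is at most $s^\beta$ for all $s$. Also $N$ is almost surely bounded. Letting $\ell\to\infty$ proves \eqref{stay}.

By \eqref{path}, \eqref{ito} and \eqref{stay}, the measure $\PP(\varphi_m\in\cdot\cap\mathcal{B},\ \mathcal{O})$ has density $\mathrm{const}\cdot(1+O(m^{-8}))$ with respect to $\rho_m$. By Lemma \ref{mom} its total mass is $1-O(m^{-8})$. The proposition follows.
\end{proof}

\begin{Thm}\label{stab}
For every $b\in\mathbb{R}$ there is $m_0$ such that {\rm(H$_m$)} holds for all $m\ge m_0$ and all networks in $\mathfrak{N}(p,S)$.
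\end{Thm}

\begin{proof}
Fix $b_0$, let $b$ vary in $[b_0,\infty)$, and let $m_2$ be a large constant. Put
\[
\Lambda(b)=\sup_{s\ge m_2+2|b|}\ \max_x\ s^{-\alpha}\|T_s\phi(x)\|_{(2)} .
\]
On a fixed network, $\Lambda$ is continuous and tends to $0$ as $b\to\infty$. It is therefore enough to show that $\Lambda(b)\le1$ implies $\Lambda(b)\le1/2$.

Suppose $\Lambda(b)\le1$ and $m\ge m_2+2|b|$, so that (H$_m$) holds. Below, $o(\cdot)$ refers to $m\to\infty$, uniformly in the network, in $b$ and in the points of $E$. Put
\[
\ell=m^{2\alpha},\qquad t=\tau/m\in[\tfrac12,\tfrac32],\qquad\psi=T_m\phi,\qquad\varphi=\varphi_m .
\]
By Lemma \ref{mom} and \eqref{k1}, for each $r$,
\begin{equation}\label{approx}
\begin{gathered}
\|\varphi(y)\|_{(r)}\le c_r\ell^{1/2},\qquad\|\varphi(y)-t\psi(y)\|_{(r)}=o(\ell^{1/2}),\\
\|\nabla U_m(\varphi)(y)-\lambda\varphi(y)^3\|_{(r)}\le c_rm^\kappa\ell^{1/2}=o(\ell^{3/2}).
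\end{gathered}
\end{equation}
For the last bound, note that the kernel $F^{j,n}$ contributes at most $c_rm^{1-j\delta+(n-2)\delta/4}\ell^{1/2}$.

Choose $x$ maximizing $\EE[\psi(x)^2]$. Let $\chi(\varphi)=\chi_0(\|\varphi\|_q/m^\beta)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We integrate the gradient of $\chi(\varphi)\varphi(x)$ by parts under $\rho_m$. To the resulting identity we apply the operator
\[
N=\tau C_mC_{b+\ell}=\frac\tau{\tau-\ell}(C_{b+\ell}-C_m).
\]
By Proposition \ref{res},
\[
\sup|N|\le cm^\kappa=o(\ell),\qquad\|N-R_{b+\ell}\|+\|C_{b+\ell}-R_{b+\ell}\|=o(1/\ell).
\]
Proposition \ref{eff} and Lemma \ref{mom} show that $|\int\chi X\,d\rho_m-\EE X(\varphi)|\le cm^{-4}\|X(\varphi)\|_{(2)}$ for every $X$. The term containing $\nabla\chi$ is negligible, since $\|\nabla\chi\|_1\le c$ and $\nabla\chi$ vanishes outside a set of probability $cm^{-8}$. We obtain the following identity between functions on $E$:
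\[
(1-\ell C_{b+\ell})\,\EE[\varphi(\cdot)\varphi(x)]+N\,\EE[\nabla U_m(\varphi)(\cdot)\,\varphi(x)]=N(\cdot,x)+O(1).
\]
Put $u=\ell^{-1}\EE[\psi(\cdot)\psi(x)]$. By \eqref{approx}, the identity becomes
\begin{equation}\label{maxp}
u=\ell R_{b+\ell}\Bigl(u-\lambda t^2\ell^{-2}\,\EE[\psi(\cdot)^3\psi(x)]\Bigr)+o(1).
\end{equation}

We have $0\le u\le u(x)\le1$. By the Cauchy--Schwarz inequality, $\EE[\psi(y)^2]\ge\ell u(y)^2$. So \eqref{Gr} gives $\EE[\psi(y)^3\psi(x)]\ge\ell^2u(y)^3$. The kernel $\ell R_{b+\ell}$ is non-negative and has mass at most $1+o(1)$. Evaluating \eqref{maxp} at $x$, we find
\[
u(x)\le\max_{0\le v\le u(x)}\Bigl(v-\frac\lambda4v^3\Bigr)+o(1).
\]
Hence $u(x)=o(1)$. If $m_2$ is large, then $u(x)\le1/4$ for all $m\ge m_2+2|b|$. This says that $\Lambda(b)\le1/2$.
\end{proof}

\subsection{Convergence of resolvents implies convergence of fields}

Let $\xi$ be a white noise on $L^2(E;\mu)$, independent of the fields. By the law of $\phi+\sigma\xi$ we mean the law of the process $(\la\phi,f\ra+\sigma\xi(f))_{f\in L^2}$. The following is our main theorem.

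\begin{Thm}\label{main}
Let $p>2$, $S<\infty$, $\lambda>0$, $b\in\mathbb{R}$ and $\sigma>0$. Let $\phi$ and $\phi'$ be the fields \eqref{law} of two networks in $\mathfrak{N}(p,S)$.
\begin{itemize}
\item[(i)] With the counterterms of Proposition \ref{fixed},
\[
d_{\mathrm{TV}}(\phi+\sigma\xi,\ \phi'+\sigma\xi)\le\Theta\bigl(\|R_1-R_1'\|_{\op}\bigr),
\]
where $\Theta$ does not depend on the networks and $\Theta(\omega)\to0$ as $\omega\to0$.
\item[(ii)] If $p>5/2$, the same holds with the counterterms \eqref{explicit} and with $\Theta(\omega)=c\omega^\theta$ for some $\theta>0$.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\Omega=\Omega(\|R_1-R_1'\|_{\op})$ be as in Proposition \ref{dep}. Let $W$ now be a Brownian motion in $\bar\F$, and put $h=\tau\phi+W_\tau$ and $h'=\tau\phi'+W_\tau$. We shall find a constant $A'$ such that, for large $m$,
\begin{equation}\label{goal}
\Omega\le m^{-A'}\quad\Longrightarrow\quad d_{\mathrm{TV}}(h,h')\le c/m .
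\end{equation}
This proves the theorem. Indeed, if $\tau\ge\sigma^{-2}$, then $\phi+\sigma\xi$ is obtained from $h/\tau$ by adding independent noise, and the same noise works for $\phi'$.

Let $\mathcal{N}$ be the law of $W_\tau$. Put $C=C_m$ and $Y(h)=\frac12(\la h,Ch\ra-\tau\tr C)$. By Proposition \ref{eff} and Theorem \ref{stab}, the law of $h$ is within $cm^{-8}$ of the probability measure
\[
\hat\rho(dh)\ \propto\ 1_{\mathcal{B}}(Ch)\,e^{Y(h)-U_m(Ch)}\,\mathcal{N}(dh).
\]
We first show that
\begin{equation}\label{L2}
\|d\hat\rho/d\mathcal{N}\|_{L^2(\mathcal{N})}\le e^{cm^2}.
\end{equation}
When $Ch\in\mathcal{B}$, both $|U_m(Ch)|$ and $\tau\|Ch\|_2^2$ are at most $cm^2$. If $x_l\ge0$ are the eigenvalues of $\tau C$, then
\[
\int e^{2Y(h)-2\tau\|Ch\|_2^2}\,\mathcal{N}(dh)=\prod_le^{-x_l}(1-2x_l+4x_l^2)^{-1/2}\le1 .
\]
By Chebyshev's inequality, the event $\{Ch\in\mathcal{B},\ |Y|\le cm\}$ has $\mathcal{N}$-probability at least $1/2$. So the normalizing constant is at least $e^{-cm^2}$, and \eqref{L2} follows. The same bound holds for $\hat\rho'$.

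We have $\|C-C'\|_{\HS}\le\Omega$ and $\sup_x\|(C-C')(x,\cdot)\|_2\le2$. Hence, under $\mathcal{N}$, the seminorm $\|(C-C')h\|_q$ has mean at most $cm^{1/2}\Omega^{2/q}$. The centered quadratic form $Y-Y'$ has standard deviation at most $cm\Omega$. A seminorm of a Gaussian vector has Gaussian tails on the scale of its mean. A centered quadratic form has exponential tails on the scale of its standard deviation. So for large $A'$ the event
\[
\mathcal{G}_0=\{\|(C-C')h\|_q\le m^{-3},\ |Y-Y'|\le m^{-1}\}
\]
has $\mathcal{N}$-probability at least $1-e^{-m^3}$. By \eqref{L2}, Lemma \ref{mom} and Proposition \ref{eff}, the set
\[
\mathcal{G}=\mathcal{G}_0\cap\{\|Ch\|_q\vee\|C'h\|_q\le2m^\beta\}
\]
has probability at least $1-cm^{-8}$ under both $\hat\rho$ and $\hat\rho'$.

On $\mathcal{G}$, \eqref{grad} gives $|U_m(Ch)-U_m(C'h)|\le c/m$. For any kernel $F$, the Cauchy--Schwarz inequality gives
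\[
\Bigl|\int F\varphi^{\otimes n}\Bigr|\le|F|_1^{1/2}\|F\|^{1/2}\|\varphi\|_{2n}^n .
\]
By Proposition \ref{dep} it follows that $|U_m(C'h)-U'_m(C'h)|\le cm^A\Omega^{1/2}\le c/m$, if $A'$ is large. Thus, on $\mathcal{G}$, the ratio of the densities of $\hat\rho$ and $\hat\rho'$ is constant up to a factor $e^{\pm c/m}$. This proves \eqref{goal}.
\end{proof}

\begin{Thm}\label{limit}
Fix $\lambda>0$, $b\in\mathbb{R}$ and one of the two rules. Let $\phi_n$ be the fields of networks in $\mathfrak{N}(p,S)$ whose $1$-order resolvents converge in operator norm to an operator $R$. Then there is a process $(\Phi(f))_{f\in L^2}$ such that the following hold.
\begin{itemize}
\item[(i)] The finite-dimensional distributions of $\phi_n$ converge to those of $\Phi$. For bounded test functions all moments converge. For every $\sigma>0$, $\phi_n+\sigma\xi\to\Phi+\sigma\xi$ in total variation.
\item[(ii)] The law of $\Phi$ depends on the sequence of networks only through $R$.
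\item[(iii)] $\Phi$ is not Gaussian.
\end{itemize}
\end{Thm}

\begin{proof}
By Theorem \ref{main}, the laws of $\phi_n+\sigma\xi$ form a Cauchy sequence in total variation. So the characteristic functionals of $\phi_n$ converge uniformly on bounded subsets of $L^2$. Their limit is continuous and defines $\Phi$. The moments converge by \eqref{Ne} and by \eqref{v2} with $v=1$. This proves (i). Interlacing two sequences proves (ii).

Suppose that $\Phi$ is Gaussian. Fix a large $m$, and then a large $n$. Let $\Gamma$ be the law of $C_m(\tau\Phi+\sqrt\tau\,\xi)$, where $C_m$ belongs to the $n$-th network. Then $\Gamma$ is a Gaussian measure on $\F$ with covariance at least $\tau C_m^2$. By (i) and Proposition \ref{eff}, $d_{\mathrm{TV}}(\Gamma,\rho_m)\le cm^{-8}$. So the set
\[
\mathcal{G}=\{|d\rho_m/d\Gamma-1|\le m^{-4}\}\subset\mathcal{B}
\]
has $\Gamma$-measure at least $1-cm^{-4}$.

Since $C_m1=1/m$, the constant function $m^{-1/2}$ has Cameron--Martin norm at most $c$ for $\Gamma$. Hence there is $\varphi$ such that $\varphi+im^{-1/2}\in\mathcal{G}$ for $i=0,\dots,4$. On $\mathcal{B}$, the function $U_m+\log(d\rho_m/d\Gamma)$ is a quadratic polynomial. So the fourth difference of $U_m$ along these five points is $O(m^{-4})$.

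On the other hand, by \eqref{k1}, the fourth derivative of $U_m$ in the direction of the constant function $1$ equals
\[
6\lambda+O\Bigl(\sum_{j\ge2}\ \sum_{4\le l\le2j+2}m^{e(j,l)+\beta(l-4)}\Bigr)=6\lambda+O(m^{-\delta/3})
\]
on the convex set $\mathcal{B}$. The fourth difference is therefore $(6\lambda+o(1))m^{-2}$. This is a contradiction.
\end{proof}

\section{Application: Dirichlet spaces and homogenization}\label{S5}

In this section, $E$ is a locally compact separable metric space and $\mu$ is a Borel probability measure without atoms. We consider Dirichlet forms $(\E,\F)$ on $L^2(E;\mu)$ such that $1\in\F$, $\E(1)=0$ and
\begin{equation}\label{Sob2}
\|u\|_{2p'}^2\le S'\E_1(u)\qquad(u\in\F)
\end{equation}
for some $p'>2$. Fix $p\in(2,p')$.

\begin{Thm}\label{Dir}
There is $S=S(p,p',S')$ such that the $1$-order resolvent of every such form is a limit in operator norm of resolvents of networks in $\mathfrak{N}(p,S)$. Consequently, for all $\lambda>0$ and $b\in\mathbb{R}$, Theorem \ref{limit} attaches to the form a non-Gaussian field $\Phi$, which is the limit along every such approximation. The estimates of Theorem \ref{main} hold for the fields of any two such forms.
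\end{Thm}

\begin{proof}
Only the first claim needs proof. The last one then follows by passing to the limit, since $\Theta$ may be taken continuous.

By \cite{CKS}, the semigroup $P_t$ has a kernel $p_t\le ct^{-p'/(p'-1)}$ for $t\le1$. In particular, $\F$ is compactly embedded into $L^2$, and by \eqref{Sob2} into $L^4$.

Take nested partitions into $N=2^n$ cells of equal measure which generate the Borel sets up to null sets. Choose $\vartheta$ with $1-1/p<\vartheta<1-1/p'$, and put $t=N^{-\vartheta}$ and $w=N^{1-1/p}$. Then $wt\to0$ and $\sup p_t=o(N)$.

Pick independent points $x_i$, one in each cell, according to the normalized restriction of $\mu$. Let $K(x,y)=p_t(x_i,y)$ for $x$ in the $i$-th cell. The function $\varrho(y)=\int K(x,y)\mu(dx)$ is a sum of independent non-negative terms of size $o(1)$, with total mean $1$. By Rosenthal's inequality, $\EE\|\varrho-1\|_r^r\to0$ for every $r$. Let $\mathsf{E}_N$ denote averaging over the cells. For $u\in\F$,
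\begin{gather*}
\EE\|Ku-\mathsf{E}_NP_tu\|_2^2=\|(1-\mathsf{E}_N)P_tu\|_2^2\to0,\\
w\,\EE\iint K(x,y)(Ku(x)-u(y))^2=w(\|u\|_2^2-\|P_tu\|_2^2)\le2wt\,\E(u)\to0 .
\end{gather*}
Passing to a subsequence, we fix points for which these convergences hold without the expectation, for all $r$ and for all $u$ in a countable dense set $\mathcal{D}\subset\F$.

For step functions $v$ define
\[
\E^N(v)=\inf_{u\in\F}\Bigl\{\E(u)+w\iint K(x,y)(v(x)-u(y))^2\Bigr\}.
\]
This quadratic form vanishes on constants and does not increase under normal contractions. So it is the form of a network. We have
\[
\Bigl|\int u^2(\varrho-1)\Bigr|\le\|\varrho-1\|_2\|u\|_4^2=o(1)\E_1(u).
\]
Hence, for large $N$, the infimum is attained and the minimizer satisfies $\E_1(u)\le c\E_1^N(v)$. By Jensen's inequality,
\[
\|v-Ku\|_{2p}^2\le w\|v-Ku\|_2^2\le\E^N(v),\qquad\|Ku\|_{2p}^{2p}\le\int|u|^{2p}\varrho\le2\|u\|_{2p'}^{2p}.
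\]
Thus \eqref{Sob} holds with a constant depending only on $p$, $p'$ and $S'$.

For $u\in\mathcal{D}$ we have $Ku\to u$ and $\limsup\E^N(Ku)\le\E(u)$. Conversely, suppose that $\E_1^N(v_N)$ is bounded. Along a subsequence, the minimizers converge weakly in $\F$ and strongly in $L^4$ to some $u$. Since $\|Kf\|_2^2\le\|\varrho\|_2\|f\|_4^2$ and $w\to\infty$, we get $v_N\to u$ in $L^2$ and $\E(u)\le\liminf\E^N(v_N)$.

It follows that, whenever $f_N\to f$ weakly in $L^2$, the minimizers of $\E_1^N(v)-2\la f_N,v\ra$ converge strongly to $R_1f$. As $R_1$ is compact, the resolvents converge in norm.
\end{proof}

\begin{Ex}[Spectral dimension below four]
If $p_t(x,y)\le ct^{-d_s/2}$ for $t\le1$ with $d_s<4$, then \eqref{Sob2} holds for some $p'>2$ \cite{CKS}. So Theorem \ref{Dir} covers Brownian motion on generalized Sierpi\'nski carpets \cite{BB} with $d_s<4$, and symmetric stable processes of index greater than $d/2$ on $\mathbb{T}^d$. The counterterm \eqref{explicit} suffices when $d_s<10/3$.
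\end{Ex}

\begin{Ex}[Random conductances]
Let $(c_e)$ be stationary ergodic conductances on the edges of $\mathbb{Z}^3$, bounded above and away from zero. Repeat those of a cube of side $N$ periodically. Divide $\mathbb{T}^3$ into $N^3$ cubic cells, and put
\[
\E^N(u)=N^{-1}\sum_{e=\{x,y\}}c_e(u(x)-u(y))^2 .
\]
The discrete Sobolev inequality gives \eqref{Sob} with $p=3$, uniformly in $N$. By linear homogenization \cite{Koz,Kun} and discrete Rellich compactness, the resolvents converge almost surely in operator norm to $(1-\nabla\cdot\bar c\nabla)^{-1}$, where $\bar c$ is a deterministic matrix.

Theorem \ref{limit} shows that, for almost every environment and for all $\lambda$ and $b$, the fields with the counterterm \eqref{explicit} converge to a field whose law does not depend on the environment. For independent identically distributed conductances, $\bar c$ is a scalar. The limit is then the same as for the constant conductance $\bar c$, so it is the usual $\Phi^4_3$ measure on the torus \cite{BFS,HM}.
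\end{Ex}

\end{document}
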